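\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ob}{\mathcal{O}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Kelvin--Voigt damping in almost every domain]{Polynomial stabilization for the wave equation with singular Kelvin--Voigt damping in almost every domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the wave equation in a bounded domain of $\R^n$ with a Kelvin--Voigt damping that may be discontinuous and acts on an arbitrary open set. The energy is known to decay logarithmically, and in some domains it decays no faster. We prove that this behavior is exceptional. In almost every domain of class $C^q$, $q\geq3$, the decay is polynomial, wherever the damping is placed and with no geometric condition. In almost every $C^\infty$ domain the rate is $t^{-1/N(t)}$, where $N$ tends to infinity as slowly as one wishes, and $N$ cannot be taken constant. The required resolvent estimate comes from two lower bounds for the Dirichlet Laplacian of a random domain: one on the gaps between its eigenvalues, and one on the mass of its eigenfunctions in every open set.
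\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A vibrating body loses energy by friction with its surroundings and by friction within its own material. In the wave equation the first effect is represented by the viscous term $a\,\partial_tu$, and the second by the Kelvin--Voigt term $-\dv(a\nabla\partial_tu)$. For viscous damping, the geometric control condition gives exponential decay \cite{BLR}, and without it the decay is at least logarithmic \cite{Le,LR}. For Kelvin--Voigt damping the regularity of $a$ matters as well. A jump of $a$ destroys exponential stability already for a string \cite{LL}, whereas a suitably regular damping near the boundary, or near a suitable part of it, gives exponential decay \cite{LiuRao,Te}. Under geometric control, Burq and Sun proved exponential decay for smooth coefficients \cite{BS2} and the optimal polynomial rate for piecewise smooth ones \cite{BS1}.

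Let $\Omega\subset\R^n$, $n\geq2$, be a bounded connected open set with boundary $\Gamma$ and outer unit normal $\nu$. The system under study is
\begin{gather}
\partial_t^2u-\Delta u-\dv(a(x)\nabla\partial_tu)=0\quad\text{in }\Omega\times(0,+\infty),\label{w1}\\
u=0\quad\text{on }\Gamma\times(0,+\infty),\label{w2}\\
u(\cdot,0)=u^0,\quad\partial_tu(\cdot,0)=u^1\quad\text{in }\Omega,\label{w3}
\end{gather}
where
\begin{equation}\label{a}
0\leq a\in L^\infty(\Omega),\qquad a\geq d>0\ \text{ on a nonempty open set }\omega\subset\Omega .
\end{equation}
Its energy $E(u,t)=\frac12\int_\Omega(|\nabla u|^2+|\partial_tu|^2)\,\ud x$ is nonincreasing, and its generator $\A$ is recalled in Section \ref{wp}.

For $a=d\,\mathbf 1_\omega$ with $\omega$ away from $\Gamma$, Ammari, Hassine and Robbiano \cite{AHR} proved that $E(u,t)=O((\ln t)^{-2k})$ for data in $\mathcal D(\A^k)$. Burq \cite{Bu} extended this to all coefficients satisfying \eqref{a}, and showed that the rate cannot be improved in an ellipse. Better rates for arbitrary $\omega$ are known in special geometries, such as rectangles \cite{Bu} and, for viscous damping, flat tori \cite{AL} and negatively curved surfaces \cite{DJN}. These results do not say what happens in a typical domain. The billiard flow suggests that little can be gained, because stable periodic rays and whispering galleries survive small perturbations of the boundary. We prove that the decay is nevertheless polynomial in almost every domain of finite smoothness.

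We first define the probability measures. Let $\Omega_0$ be a bounded connected $C^\infty$ domain with boundary $\Gamma_0$ and outer normal $\nu_0$. Let $y+\varrho\nu_0(y)$, $y\in\Gamma_0$, $|\varrho|<4\varrho_0$, be collar coordinates. If $\|f\|_{L^\infty(\Gamma_0)}<\varrho_0$, we denote by $\Omega_f$ the domain obtained by moving $\Gamma_0$ to $\{\varrho=f(y)\}$. Every bounded connected $C^3$ domain is of the form $\Omega_{f_0}$ for some $\Omega_0$ and some $f_0\in C^3(\Gamma_0)$ with $\|f_0\|_\infty\leq\varrho_0/2$. We fix such an $f_0$.

For $m\geq1$ let $(y_{m,i})_i$ be a maximal $2^{-m}$-separated subset of $\Gamma_0$. Set $b_{m,i}(y)=b_0(2^m(y-y_{m,i}))$, where $b_0\in C_0^\infty(B(0,2))$ satisfies $0\leq b_0\leq1$ and equals $1$ on $B(0,1)$. Given a nondecreasing function $s:[1,\infty)\to[4,\infty)$, put $\Theta(R)=R^{s(R)}$ and
\begin{equation}\label{f}
f=f_0+\sum_{m\geq1}\alpha_m\sum_i\xi_{m,i}\,b_{m,i},\qquad\alpha_m=\frac{\varepsilon}{\Theta(2^m)} .
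\end{equation}
The $\xi_{m,i}$ are independent and uniformly distributed in $[-1,1]$. The number $\varepsilon\in(0,1]$ is arbitrary, except that $\|f\|_\infty<\varrho_0$ is required whenever all $|\xi_{m,i}|\leq2$. The bumps of one level have bounded overlap, so the series converges in $C^q$ for every integer $q<\sup s$.

\begin{thm}\label{T1}
Let $q\geq3$ be an integer, $f_0\in C^q(\Gamma_0)$ and $s\equiv q+1$. Then $\Omega=\Omega_f$ is of class $C^q$ and almost surely has the following property. For every $a$ satisfying \eqref{a} there is $\gamma>0$ such that, for every $k\geq1$ and some $C>0$, the solutions of \eqref{w1}--\eqref{w3} satisfy
\[
E(u,t)\leq\frac{C}{(1+t)^{2k\gamma}}\|(u^0,u^1)\|^2_{\mathcal D(\A^k)},\qquad t\geq0 .
\]
\end{thm}

\begin{thm}\label{T2}
Let $N:[1,\infty)\to[1,\infty)$ be nondecreasing and unbounded. One can choose $s$ so that, for every $f_0\in C^\infty(\Gamma_0)$, the domain $\Omega=\Omega_f$ is of class $C^\infty$ and almost surely has the following property. For every $a$ satisfying \eqref{a} and every $k\geq1$ there is $C>0$ such that
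\[
E(u,t)\leq C\,t^{-2k/N(t)}\|(u^0,u^1)\|^2_{\mathcal D(\A^k)},\qquad t\geq1 .
\]
\end{thm}

The exceptional null set does not depend on the damping. Since $f_0$ is arbitrary and $\varepsilon$ may be as small as we like, the good domains are dense, and they are prevalent in the sense of \cite{HSY}. Both theorems also hold for viscous damping (see Section \ref{stab}).

Neither statement can be strengthened in the obvious ways. The ellipse shows that exceptional domains exist. Next, let $\Omega$ be a $C^\infty$ planar domain with positively curved boundary, and let $\supp a$ be compact in $\Omega$. The whispering gallery quasimodes of Lazutkin \cite{La} have errors $O(\lambda^{-\infty})$ and can be cut off away from $\supp a$, so they rule out every polynomial rate. These domains form an open set. Hence $N$ cannot be constant in Theorem \ref{T2}. We do not determine the best exponent $\gamma$ in Theorem \ref{T1}; ours depends on $\Omega$ and $\omega$.

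The decay rates follow from a result on the undamped operator. Let $\mu_1\leq\mu_2\leq\cdots$ be the Dirichlet eigenvalues of $-\Delta$ in $\Omega_f$, with real orthonormal eigenfunctions $\varphi_j$. Write $\Theta^{\circ p}$ for the $p$-th iterate of $\Theta$, and assume that
\begin{equation}\label{slow}
\text{for every }p,\qquad\Theta^{\circ p}(R)\leq R^{\ln R}\quad\text{for large }R .
\end{equation}
If $s$ is constant, then $\Theta^{\circ p}(R)$ is a power of $R$ and \eqref{slow} holds.

\begin{thm}\label{T3}
Assume \eqref{slow}. Almost surely, for every nonempty open set $\omega\subset\Omega_f$ there is $p$ such that, for all large $j$,
\[
\mu_{j+1}-\mu_j\geq\frac1{\Theta^{\circ p}(j)},\qquad\|\varphi_j\|_{L^2(\omega)}\geq\frac1{\Theta^{\circ p}(j)} .
\]
\end{thm}

The first bound is a quantitative form of the generic simplicity of the spectrum \cite{Mi,Uh}, a property used for stabilization in \cite{OZ}. The second should be compared with the bound $\e^{-C\sqrt{\mu_j}}$ given by Carleman estimates \cite{DF,LR}, which is attained in the ellipse. A polynomial bound of a different kind was obtained in \cite{LSW}, for exterior problems in a fixed geometry, by discarding a small set of frequencies. No frequency can be discarded in a decay problem.

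The mechanism is that a small bump of the boundary scatters an eigenfunction in all directions. If $\partial_\nu\varphi_j$ is not too small at a point, then $\varphi_j$ is unlikely to be very small in a region visible from that point, and finitely many such steps reach $\omega$. Averaging over one coefficient at a time is borrowed from the theory of random Schr\"odinger operators \cite{We,Min,DE}. We also use complex source beams \cite{De} and the propagation of smallness of Logunov and Malinnikova \cite{LM}, taken to the boundary by reflection as in \cite{BM}. The last step follows the perturbative argument of \cite{Bu}.

Section \ref{wp} recalls the functional setting. The two bounds of Theorem \ref{T3} are proved in Sections \ref{gap} and \ref{obs}. In Section \ref{stab} we derive the resolvent estimate and the decay rates.

\section{Well-posedness and strong stability}\label{wp}

Let $\mathcal H=H^1_0(\Omega)\times L^2(\Omega)$, with norm $(\|\nabla u\|_{L^2}^2+\|v\|_{L^2}^2)^{1/2}$, and set
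\begin{gather*}
\A(u,v)=(v,\Delta u+\dv(a\nabla v)),\\
\mathcal D(\A)=\{(u,v)\in\mathcal H:\ v\in H^1_0(\Omega),\ \Delta u+\dv(a\nabla v)\in L^2(\Omega)\}.
\end{gather*}
Then \eqref{w1}--\eqref{w3} is the evolution equation generated by $\A$, and
\begin{equation}\label{diss}
\operatorname{Re}\langle\A(u,v),(u,v)\rangle=-\int_\Omega a|\nabla v|^2\,\ud x .
\end{equation}
We use two known results. For the first, see \cite[Section 2]{AHR} and \cite[Proposition 2.1]{Bu}.

\begin{thm}\label{known1}
If $\Omega$ is of class $C^2$ and $a$ satisfies \eqref{a}, then $\A$ generates a semigroup of contractions and has no spectrum on $i\R$. In particular the semigroup is strongly stable.
\end{thm}

\begin{thm}[\cite{BD,BT}]\label{known2}
Let $M(R)=\sup_{|\lambda|\leq R}\|(\A-i\lambda)^{-1}\|$ and
\[
M_{\log}(R)=M(R)\big(\ln(1+M(R))+\ln(1+R)\big).
\]
Then $\|\e^{t\A}\A^{-1}\|\leq C/M_{\log}^{-1}(t/C)$ for large $t$. If $M(R)=O(R^\beta)$ with $\beta>0$, then $\|\e^{t\A}\A^{-1}\|=O(t^{-1/\beta})$.
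\end{thm}

\section{Spacing estimate}\label{gap}

A positive sequence $(G_j)$ is called \emph{tame} if $G_j\leq\Theta^{\circ p}(j)$ for some $p$ and all large $j$. Since $\Theta$ is increasing and $\Theta(R)\geq R^4$, products and positive powers of tame sequences are tame, and so is $(\Theta(G_j))$ if $G_j\geq1$ is tame.

Let $\mathcal F$ be the set of functions \eqref{f} with all $|\xi_{m,i}|\leq2$. It is compact in $C^3(\Gamma_0)$, so the following estimates are uniform for $\Omega=\Omega_f$, $f\in\mathcal F$. We always take $j\geq2$, so that $j^C$ absorbs constants. Comparison with two balls gives $cj^{2/n}\leq\mu_j\leq Cj^{2/n}$. If $v=g$ on $\Gamma$, Schauder estimates and interpolation give
\begin{equation}\label{sch}
\|v\|_{C^2(\overline\Omega)}\leq j^C\big(\|v\|_{L^2}+\|(\Delta+\mu_j)v\|_{C^1(\overline\Omega)}+\|g\|_{C^3(\overline\Omega)}\big).
\end{equation}
In particular $\|\varphi_l\|_{C^2}\leq j^C$ for $l\leq j+1$. Rellich's identity $\int_\Gamma(x\cdot\nu)|\partial_\nu\varphi_j|^2=2\mu_j$ gives
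\begin{equation}\label{rel}
\max_\Gamma|\partial_\nu\varphi_j|\geq c .
\end{equation}

We say that $y+\varrho\nu_0(y)$ lies \emph{above} $y$. Consider one bump $b=b_{m,i}$, and write $r=2^{-m}$ and $\alpha=\alpha_m\leq r^4$. Let $X$ be the smooth vector field $b(y)\partial_\varrho$, cut off in $\varrho$ outside $\{|\varrho|\leq2\varrho_0\}$, and let $\Phi_\tau$ be its flow. Then $\|X\|_{C^l}\leq C_lr^{-l}$ and $X\cdot\nu\geq cb$ on $\Gamma$. Moreover $\Phi_\tau(\Omega_f)=\Omega_{f+\tau b}$ when $f$ and $f+\tau b$ belong to $\mathcal F$.

\begin{prop}\label{Pgap}
There is a tame sequence $(G_j)$ such that, almost surely, $\mu_{j+1}-\mu_j\geq1/G_j$ for all large $j$.
\end{prop}

\begin{proof}
The idea is that $S(f)=\mu_1+\dots+\mu_j$ is semiconcave in each coefficient, and that a small gap forces a sharp bend in its graph. Fix a large $j$, and let $m$ be the least integer with $r=2^{-m}\leq j^{-C_0}$. The constant $C_0$ is chosen in Step 2.

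\emph{Step 1: semiconcavity.} Let $b=b_{m,i}$. Define a unitary map $T_\tau:L^2(\Omega)\to L^2(\Phi_\tau(\Omega))$ by $(T_\tau v)\circ\Phi_\tau=(\det D\Phi_\tau)^{-1/2}v$. It maps $H^1_0$ to $H^1_0$, and
\[
Q(\tau,v):=\|\nabla T_\tau v\|_{L^2}^2=\int_\Omega\Big|(D\Phi_\tau)^{-T}\Big(\nabla v-\frac v2\nabla\ln\det D\Phi_\tau\Big)\Big|^2\ud x .
\]
Hence $|\partial_\tau Q|+|\partial_\tau^2Q|\leq Cr^{-C}\|\nabla v\|_{L^2}^2$ for $|\tau|\leq4\alpha$. Write $Q'(v)=\partial_\tau Q(0,v)$. By Ky Fan's minimum principle, for every real unit vector $v$ in the span of $\varphi_j$ and $\varphi_{j+1}$,
\[
S(f+\tau b)\leq\sum_{l<j}Q(\tau,\varphi_l)+Q(\tau,v).
\]
Thus there is $\Lambda=j^C$ such that $\tau\mapsto S(f+\tau b)$ is $\Lambda$-Lipschitz as long as $f+\tau b\in\mathcal F$.

For $0<h\leq\alpha$ put $D_i=S(f+hb)+S(f-hb)-2S(f)$. We use the last inequality with $\varphi_j$ for $\tau=h$, and with $v$ for $\tau=-h$. The first order terms with $l<j$ cancel, and after enlarging $\Lambda=j^C$ we get
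\begin{equation}\label{D}
D_i\leq\Lambda h^2+\big(Q(0,v)-\mu_j\big)+h\big(Q'(\varphi_j)-Q'(v)\big).
\end{equation}
The choice $v=\varphi_j$ shows that $\Lambda h^2-D_i\geq0$.

Now freeze all coefficients except $\tau=\alpha\xi_{m,i}$, which is uniform in $[-\alpha,\alpha]$, and regard $S$ as a function of $\tau$. Then
\[
\int_{-\alpha}^\alpha D_i\,\ud\tau=\Big(\int_\alpha^{\alpha+h}-\int_{-\alpha}^{-\alpha+h}\Big)\big(S(\tau)-S(\tau-h)\big)\,\ud\tau\geq-2\Lambda h^2 .
\]
Consequently
\begin{equation}\label{ED}
\mathbb E(\Lambda h^2-D_i)\leq2\Lambda h^2/\alpha .
\end{equation}

\emph{Step 2: the effect of a small gap.} Put $\Gamma_j=\mu_{j+1}-\mu_j$. By \eqref{rel} there is $x\in\Gamma$ with $|\partial_\nu\varphi_j(x)|\geq c$. Choose a real unit vector $v$ in the span of $\varphi_j$ and $\varphi_{j+1}$ with $\partial_\nu v(x)=0$. Choose $i$ so that $x$ lies above $\overline B(y_{m,i},r)$. If $C_0$ is large, \eqref{sch} gives $|\partial_\nu\varphi_j|^2-|\partial_\nu v|^2\geq c^2/2$ on the part of $\Gamma$ above $\supp b_{m,i}$.

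The derivative of $T_\tau v$ at $\tau=0$ is $\dot v=-X\cdot\nabla v-\frac12(\dv X)v$. It is orthogonal to $v$ and equals $-(X\cdot\nu)\partial_\nu v$ on $\Gamma$. Green's formula gives the Hadamard type identity
\begin{align*}
Q'(v)&=2\int_\Omega\nabla\dot v\cdot\nabla v+\int_\Gamma(X\cdot\nu)|\partial_\nu v|^2\\
&=-\int_\Gamma(X\cdot\nu)|\partial_\nu v|^2-2\int_\Omega\dot v\,(\Delta+\mu_j)v .
\end{align*}
The last integral is $O(j^C\Gamma_j)$, and it vanishes if $v$ is replaced by $\varphi_j$. Therefore
\[
Q'(\varphi_j)-Q'(v)\leq-2\eta+j^C\Gamma_j,\qquad\eta=c'r^{n-1},
\]
for some $c'>0$. Take $h=\alpha j^{-C_1}$ with $C_1$ large. If $\Gamma_j\leq\eta h/2$, then the left-hand side is at most $-\eta$, and \eqref{D} gives $\Lambda h^2-D_i\geq\eta h/2$.

There are $O(r^{1-n})$ indices $i$. By \eqref{ED} and Markov's inequality,
\[
\mathbb P(\Gamma_j\leq\eta h/2)\leq Cr^{1-n}\frac{\Lambda h}{\alpha\eta}\leq j^{C-C_1}\leq j^{-2}.
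\]
The sequence $2/(\eta h)$ is tame, and the Borel--Cantelli lemma concludes the proof.
\end{proof}

\section{Observability estimate}\label{obs}

To an open ball $B\subset\R^n$ we attach an interior and a boundary \emph{observation},
\[
\Ob(v)=\|v\|_{L^2(\Omega\cap B)}\qquad\text{and}\qquad\Ob(v)=\sup_{\Gamma\cap B}|\partial_\nu v| .
\]
Fix one of them. A \emph{probe} for $\varphi_j$ is a function $w\in C^2(\overline\Omega)$ such that
\begin{equation}\label{probe}
(\Delta+\mu_j)w=\psi+\kappa\varphi_j,\qquad\int_\Omega w\varphi_j=0,
\end{equation}
where $\kappa$ is a constant and
\begin{itemize}
\item in the interior case, $\psi=0$ outside $B$ and $w=0$ on $\Gamma$;
\item in the boundary case, $\psi=0$ in $\Omega$ and $w=0$ on $\Gamma\setminus B$.
\end{itemize}
Green's formula gives $\kappa=-\int_\Omega\psi\varphi_j-\int_\Gamma w\,\partial_\nu\varphi_j$, so
\begin{equation}\label{kappa}
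|\kappa|\leq C\big(\|\psi\|_{L^\infty(\Omega)}+\|w\|_{L^\infty(\Gamma)}\big)\Ob(\varphi_j).
\end{equation}
We say that $\varphi_j$ is \emph{$G$-sensitive} at $x\in\Gamma$ if
\begin{equation}\label{iso}
|\mu_l-\mu_j|\geq1/G\quad\text{for all }l\neq j,
\end{equation}
and if there is a real probe $w$ with
\[
\|w\|_{C^2}+\|\psi\|_\infty\leq G,\qquad\min\big(\dist(x,B),\ |\partial_\nu\varphi_j(x)|,\ |\partial_\nu w(x)|\big)\geq1/G .
\]
This property is preserved when $G$ increases.

We first show that a sensitive eigenfunction is unlikely to have a very small observation. Then we construct probes.

\begin{prop}\label{Pprob}
Fix an observation $\Ob$ and a tame sequence $(G_j)$. There is a tame sequence $(G_j')$ such that, almost surely, the following holds for all large $j$: if $\varphi_j$ is $G_j$-sensitive at some point, then $\Ob(\varphi_j)>1/G_j'$.
\end{prop}

\begin{proof}
We may assume that $G=G_j\geq j$. Let $m$ be the least integer with $r=2^{-m}\leq G^{-C_0}$, where $C_0$ is large. For $\delta>0$, let $\mathcal E_i$ be the event that $\Ob(\varphi_j)\leq\delta$ and that $\varphi_j$ is $G$-sensitive at a point above $\overline B(y_{m,i},r)$. Pulling the probes back to $\overline\Omega_0$ exhibits $\mathcal E_i$ as the projection of a Borel set, so it is measurable for the completed measure. Let $b=b_{m,i}$. We claim that
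\begin{equation}\label{claim}
f\in\mathcal E_i,\quad f-\tau b\in\mathcal E_i,\quad0<\tau\leq2\alpha\quad\Longrightarrow\quad\sigma:=\tau r^{n-1}\leq CG^3\delta .
\end{equation}

Let $\Omega=\Omega_f$ and $\Omega'=\Omega_{f-\tau b}\subset\Omega$. Denote by $\mu',\varphi'$ the $j$-th eigenvalue and eigenfunction of $\Omega'$, and extend $\varphi'$ by zero. Let $x$ and $w$ be the point and the probe given by sensitivity in $\Omega$. The displaced part $\Sigma$ of $\partial\Omega'$ lies within distance $Cr$ of $x$, and the two domains coincide in $B$. For $v\in C^2(\overline\Omega)$,
\begin{equation}\label{green}
\int_{\Omega'}\varphi'(\Delta+\mu')v=-\int_{\partial\Omega'}v\,\partial_\nu\varphi' .
\end{equation}

We begin by comparing $\varphi'$ with $\varphi_j$. The map $\Phi_{-\tau}$ is $(1+C\tau/r)$-bi-Lipschitz. Hence the min-max principle gives
\[
0\leq\mu'-\mu_j\leq C\mu_j\tau/r\leq j^Cr^3 .
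\]
Put $c_l=\int\varphi'\varphi_l$. For $l\leq j$ we have $|\varphi_l|\leq j^C\tau$ on $\Sigma$, so \eqref{green} yields
\begin{equation}\label{cl}
(\mu'-\mu_l)|c_l|\leq j^C\sigma .
\end{equation}
By \eqref{iso}, $|c_l|\leq j^CG\sigma$ for $l<j$. Since $\varphi'\in H^1_0(\Omega)$, we also have $\sum_l(\mu_l-\mu_j)c_l^2=\mu'-\mu_j$, and therefore
\[
\sum_{l>j}c_l^2\leq G\Big(\mu'-\mu_j+\mu_j\sum_{l<j}c_l^2\Big).
\]
Altogether $\sum_{l\neq j}c_l^2\leq G^Cr^3\leq r^2$ if $C_0$ is large. Thus $|c_j|\geq1/2$. Using \eqref{cl} with $l=j$ and the orthogonality of $w$ to $\varphi_j$, we obtain
\begin{equation}\label{second}
(\mu'-\mu_j)\Big|\int\varphi'w\Big|\leq j^CGr\sigma .
\end{equation}

Now take $v=w$ in \eqref{green}. The terms involving $\psi$, $\kappa$ and the values of $w$ on $\Gamma\cap B$ are $O(G\delta)$, by \eqref{kappa} and because $\Ob(\varphi_j),\Ob(\varphi')\leq\delta$. With \eqref{second} this gives
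\begin{equation}\label{upper}
\Big|\int_\Sigma w\,\partial_\nu\varphi'\Big|\leq CG\delta+j^CGr\sigma .
\end{equation}
On the other hand, $w$ vanishes on $\Gamma$ near $x$. At the point of $\Sigma$ above $y$, the mean value theorem gives
\[
w=-\tau b(y)\big(\nu_0(y)\cdot\nu(x)\,\partial_\nu w(x)+O(rG)\big).
\]
So $w$ has constant sign on $\Sigma$, and $|w|\geq c\tau b/G$ there. Since $f-\tau b\in\mathcal E_i$, estimate \eqref{sch} shows that $\partial_\nu\varphi'$ also has constant sign on $\Sigma$, with $|\partial_\nu\varphi'|\geq1/(2G)$. The left-hand side of \eqref{upper} is therefore at least $c\sigma G^{-2}$. For $C_0$ large the last term of \eqref{upper} is absorbed, and \eqref{claim} follows.

By \eqref{claim}, every section of $\mathcal E_i$ in the variable $\xi_{m,i}$ has diameter at most $CG^3\delta/(\alpha r^{n-1})$. Fubini's theorem and summation over $i$ give
\[
\mathbb P\Big(\bigcup_i\mathcal E_i\Big)\leq CG^3\delta\,\alpha^{-1}r^{2-2n}.
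\]
Choose $1/\delta=G_j'=j^2G^3\alpha^{-1}r^{2-2n}$, which is tame, and apply the Borel--Cantelli lemma.
\end{proof}

The construction of probes is deterministic. Until the end of the proof of Proposition \ref{Pdet}, $\Omega$ is a fixed $C^3$ domain on which the constants may depend.

We use the following case of \cite[Theorem 5.1]{LM}. Let $H$ be a real solution of $\dv(A\nabla H)=0$ in $B(0,2)\subset\R^{n+1}$, with $A$ symmetric, uniformly elliptic and Lipschitz. Let $F\subset B(0,1)$ have $n$-dimensional Hausdorff content at least $m_0>0$. Then
\begin{equation}\label{LM}
\sup_{B(0,1)}|\nabla H|\leq C\big(\sup_F|\nabla H|\big)^\theta\big(\sup_{B(0,2)}|\nabla H|\big)^{1-\theta},
\end{equation}
where $C$ and $\theta\in(0,1)$ depend only on $n$, $m_0$, and the ellipticity and Lipschitz constants of $A$.

\begin{lem}\label{Lsmall}
There are $C,R_0>0$ and $\theta\in(0,1)$ with the following property. Let $x\in\Gamma$, $0<R\leq R_0$ and $\Gamma_R=\Gamma\cap B(x,R)$. Let $H$ be real and harmonic in $Z=(\Omega\cap B(x,CR))\times(-CR,CR)$, of class $C^1$ in $\overline Z$, and zero on $\overline Z\cap(\Gamma\times\R)$. If $F\subset\Gamma_R$ and $|F|\geq|\Gamma_R|/2$, then
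\[
\sup_{\Gamma_R\times\{0\}}|\nabla H|\leq C\big(\sup_{F\times(-R,R)}|\nabla H|\big)^\theta\big(\sup_Z|\nabla H|\big)^{1-\theta}.
\]
\end{lem}

\begin{proof}
In normal coordinates for $\Gamma$, the Euclidean metric is of class $C^1$ and has no mixed normal--tangential terms. Its even extension across $\Gamma$ is Lipschitz, and the odd extension of $H$ solves the corresponding equation in divergence form. Rescale by a fixed multiple of $R$, which does not increase the Lipschitz constant. The set $F\times(-R,R)$ becomes a subset of a hyperplane whose measure, and hence whose content, is bounded below. Apply \eqref{LM}.
\end{proof}

The next lemma provides an exact solution of the Helmholtz equation that passes through a ball of radius $O(L/\lambda)$ and is exponentially small in $L$ outside a cone.

\begin{lem}\label{Lbeam}
For $x\in\R^n$, $|e|=1$ and $\lambda,L\geq1$, set
\[
U(y)=\int_{\mathbb S^{n-1}}\exp\big(i\lambda(y-x)\cdot\varsigma+L(e\cdot\varsigma-1)\big)\,\ud\varsigma ,
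\]
and let $\vartheta$ be the angle between $y-x$ and $e$. Then $(\Delta+\lambda^2)U=0$ and $|\partial^\beta U|\leq C_\beta\lambda^{|\beta|}$. Moreover:
\begin{enumerate}
\item[(i)] For each $\delta_0\in(0,1)$ there is $C_1$ such that $|U|+\lambda^{-1}|\nabla U|\leq C\e^{-\delta_0L/2}$ whenever $|\cos\vartheta|\leq1-\delta_0$ and $|y-x|\geq C_1L/\lambda$.
\item[(ii)] Let $L\to\infty$ and $L^2/\lambda\to0$. Uniformly for $\cos\vartheta\geq1/2$ and $|y-x|$ in a compact subset of $(0,\infty)$,
\[
\im(\overline U\,e\cdot\nabla U)=\lambda|U|^2(\cos\vartheta+o(1)),
\]
and $|U|\geq c\lambda^{(1-n)/2}$ if $\vartheta=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertions are immediate. Let
\[
\mathcal J(\zeta)=\int_{\mathbb S^{n-1}}\e^{i\zeta\varsigma_1}\,\ud\varsigma=(2\pi)^{n/2}\zeta^{1-n/2}J_{n/2-1}(\zeta),\qquad P=\lambda|y-x| .
\]
Rotation invariance and analytic continuation give $U=\e^{-L}\mathcal J(\zeta)$, where $\zeta^2=P^2-L^2-2iLP\cos\vartheta$. For $P\geq4L$ we may take
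\[
\zeta=P-iL\cos\vartheta+O(L^2/P),\qquad\nabla\zeta=\lambda\,\frac{\lambda(y-x)-iLe}{\zeta}.
\]
Since $|\mathcal J|+|\mathcal J'|\leq C\e^{|\im\zeta|}$, we get (i).

In the situation of (ii), $\arg\zeta\to0$ and $\im\zeta=-L\cos\vartheta+o(1)\to-\infty$. The classical asymptotics of Bessel functions give
\[
\mathcal J(\zeta)=c_n\zeta^{(1-n)/2}\e^{i\zeta}(1+o(1)),\qquad\mathcal J'(\zeta)=i\mathcal J(\zeta)(1+o(1)),
\]
with $c_n\neq0$. As $e\cdot\nabla\zeta=\lambda(\cos\vartheta+o(1))$, both statements follow.
\end{proof}

We say that $x\in\Gamma$ \emph{sees} $z\in\overline\Omega\setminus\{x\}$ if the open segment $(x,z)$ is contained in $\Omega$ and is transversal to $\Gamma$ at each endpoint lying on $\Gamma$. This relation is symmetric on $\Gamma$, and it persists under small displacements of $x$ along $\Gamma$.

\begin{prop}\label{Pdet}
Suppose that $x_*$ sees $z$, and let $B$ be a ball with $z\in B$ and $x_*\notin\overline B$. If $z\in\Omega$, assume $\overline B\subset\Omega$ and let $\Ob$ be the interior observation. If $z\in\Gamma$, let $\Ob$ be the boundary observation. There are a neighborhood $\mathcal N$ of $x_*$ in $\Gamma$ and a constant $C_*$ such that the following holds for all large $j$ and all $G$ with $j\leq G\leq j^{\ln j}$. If \eqref{iso} holds and
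\[
\sup_{\mathcal N}|\partial_\nu\varphi_j|>1/G,\qquad\Ob(\varphi_j)\leq G^{-C_*},
\]
then $\varphi_j$ is $G^{C_*}$-sensitive at some point.
\end{prop}

\begin{proof}
Let $x\in\mathcal N$ satisfy $|\partial_\nu\varphi_j(x)|\geq1/G$. Put $\ell=|z-x|$, $e=(z-x)/\ell$ and $\lambda=\sqrt{\mu_j}$. Let $U$ be the beam of Lemma \ref{Lbeam} with $L=C_2\ln G$, where $C_2$ is fixed in Step 3. Then $L\to\infty$ and $L^2/\lambda\to0$ as $j\to\infty$. In Steps 1--3 the exponents $C$ do not depend on $C_2$.

\emph{Step 1: definition of the probe.} Choose a ball $B'\Subset B$ centered at $z$, of radius less than $\ell/3$, and a function $\chi_z\in C_0^\infty(B)$ equal to $1$ on $B'$. Let $\chi$ be a cutoff equal to $1$ within distance $\rho$ of $[x,z]$ and supported within distance $2\rho$ of it, where $\rho$ is small.

The set $\Gamma\cap\supp\chi$ stays close to the endpoints of the segment, and $\Gamma$ is transversal to $e$ at $x$. The line through $x$ and $z$ meets $\supp\nabla\chi$ only just behind $x$, which is outside $\overline\Omega$, and just beyond $z$, which is outside $\overline\Omega$ if $z\in\Gamma$. Hence, for small $\delta_0>0$, the double cone $\mathcal C=\{y\neq x:|\cos\vartheta|>1-\delta_0\}$ has the following properties:
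\begin{itemize}
\item $\mathcal C\cap\Gamma\cap\supp\chi$ is contained in $B'$, and is empty if $z\in\Omega$;
\item $\mathcal C\cap\overline\Omega\cap\supp\nabla\chi$ is contained in $B'$, and is empty if $z\in\Gamma$.
\end{itemize}
These choices are uniform in $x$ if $\mathcal N$ is small. Let $R=C_1L/\lambda$, with $C_1$ given by Lemma \ref{Lbeam}(i), and let $\Gamma_R=\Gamma\cap B(x,R)$.

Set $V=\chi U$, and define
\[
(\psi,g)=\big(\chi_z(\Delta+\mu_j)V,\ 0\big)\ \text{ if }z\in\Omega,\qquad(\psi,g)=(0,\ \chi_zV)\ \text{ if }z\in\Gamma .
\]
Let $W$ be the complex probe solving \eqref{probe} with $W=g$ on $\Gamma$. It is obtained by expanding $W-g$ in eigenfunctions, the constant $\kappa$ being determined by the solvability condition. By \eqref{iso}, \eqref{kappa} and \eqref{sch},
\begin{equation}\label{W}
\|W\|_{C^2}+\|\psi\|_\infty\leq G^C,\qquad|\kappa|\leq j^C\Ob(\varphi_j).
\end{equation}
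By Lemma \ref{Lbeam}(i) and the properties of $\mathcal C$, the difference $Y=V-W$ satisfies
\begin{equation}\label{Y}
\begin{gathered}
\|(\Delta+\mu_j)Y\|_{L^2(\Omega)}\leq C\lambda\e^{-\delta_0L/2}+|\kappa|,\\
Y=U\ \text{ on }\Gamma_R,\qquad|Y|\leq C\e^{-\delta_0L/2}\ \text{ on }\Gamma\setminus\Gamma_R .
\end{gathered}
\end{equation}

\emph{Step 2: the beam carries flux through $\Gamma_R$.} The field $\mathbf J=\im(\overline U\nabla U)$ is divergence free. Let $\chi_1(y)=\beta((y-x)\cdot e/\ell)$, where $\beta$ is a fixed smooth nonincreasing function equal to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. Then
\[
\int_\Gamma\chi\chi_1\,\mathbf J\cdot\nu=\int_\Omega\chi\,\mathbf J\cdot\nabla\chi_1+\int_\Omega\chi_1\,\mathbf J\cdot\nabla\chi .
\]
Since $\chi_1$ vanishes on $B'$, the last integral and the contribution of $\Gamma\setminus\Gamma_R$ are $O(\lambda\e^{-\delta_0L})$. By Lemma \ref{Lbeam}(ii),
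\[
\chi\,\mathbf J\cdot\nabla\chi_1\leq-c\lambda\chi|\nabla\chi_1||U|^2 .
\]
The same lemma and the bound $|\nabla U|\leq C\lambda$ give $|U|\geq c\lambda^{(1-n)/2}$ within distance $c\lambda^{-(n+1)/2}$ of the middle third of the segment. Consequently
\begin{equation}\label{flux}
\Big|\im\int_{\Gamma_R}\overline U\,\partial_\nu U\Big|\geq j^{-C}-C\lambda\e^{-\delta_0L}.
\end{equation}

\emph{Step 3: the probe is not small on $\Gamma_R$.} Green's formula gives
\[
\im\int_\Gamma\overline Y\partial_\nu Y=\im\int_\Omega\overline Y(\Delta+\mu_j)Y .
\]
On $\Gamma_R$ we have $\partial_\nu Y=\partial_\nu U-\partial_\nu W$. So \eqref{W} and \eqref{Y} imply
\[
\Big|\im\int_{\Gamma_R}\overline U\,\partial_\nu U\Big|\leq C\sup_{\Gamma_R}|\partial_\nu W|+G^C\big(\e^{-\delta_0L/2}+\Ob(\varphi_j)\big).
\]
We now fix $C_2$ large and require $C_*$ to be large. Comparison with \eqref{flux} shows that one of the real probes $w=\operatorname{Re}W$ and $w=\im W$ satisfies
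\begin{equation}\label{wbig}
\sup_{\Gamma_R}|\partial_\nu w|\geq j^{-C}.
\end{equation}
From now on $\kappa$ denotes the real constant associated with $w$.

\emph{Step 4: a common point.} Near $\{x\}\times\R$, the functions
\[
\e^{\lambda x_{n+1}}\varphi_j\qquad\text{and}\qquad\e^{\lambda x_{n+1}}\Big(w-\frac{\kappa\,x_{n+1}}{2\lambda}\,\varphi_j\Big)
\]
are harmonic in $\Omega\times\R$ and vanish on $\Gamma\times\R$. Because $\lambda R=C_1C_2\ln G$, the exponential factor is bounded by a fixed power of $G$ on the set $Z$ of Lemma \ref{Lsmall}.

Let $C_3$ be a large constant, and take $C_*$ so large that $|\kappa|\leq G^{-C_3}$. If $|\partial_\nu w|\leq G^{-C_3}$ on at least half of $\Gamma_R$, then Lemma \ref{Lsmall} gives
\[
\sup_{\Gamma_R}|\partial_\nu w|\leq G^{C-\theta C_3},
\]
with $C$ independent of $C_3$. For $C_3$ large this contradicts \eqref{wbig}. In the same way, $|\partial_\nu\varphi_j(x)|\geq1/G$ prevents $|\partial_\nu\varphi_j|\leq G^{-C_3}$ from holding on half of $\Gamma_R$. Hence both normal derivatives exceed $G^{-C_3}$ in absolute value at some point of $\Gamma_R$. The distance from this point to $B$ is bounded below. In view of \eqref{W}, $\varphi_j$ is $G^{C_*}$-sensitive there if $C_*$ is large enough.
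\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Almost surely, the conclusion of Proposition \ref{Pgap} holds, and so does that of Proposition \ref{Pprob} for all sequences $G_j=\Theta^{\circ p}(j)$ and for both observations on all balls with rational center and radius. Fix such a domain $\Omega$. The first inequality of the theorem is then proved.

Let $x_*$, $z$ and a rational ball $B$ be as in Proposition \ref{Pdet}. Any tame sequence can be enlarged to one that dominates $j$ and satisfies \eqref{iso} for large $j$, and it is then eventually at most $j^{\ln j}$ by \eqref{slow}. Propositions \ref{Pdet} and \ref{Pprob} therefore give a neighborhood $\mathcal N$ of $x_*$ with this property: for every tame $(G_j)$ there is a tame $(G_j')$ such that, for large $j$,
\begin{equation}\label{step}
\sup_{\mathcal N}|\partial_\nu\varphi_j|\geq1/G_j\quad\Longrightarrow\quad\Ob(\varphi_j)\geq1/G_j' .
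\end{equation}

Fix a nonempty open set $\omega\subset\Omega$. Let $\mathcal G$ be the set of points of $\Gamma$ that have a neighborhood $\mathcal N$ with the same property, but with $\|\varphi_j\|_{L^2(\omega)}$ in place of $\Ob(\varphi_j)$. This set is open in $\Gamma$. By \eqref{step}, applied with a small ball $B$, every boundary point that sees a point of $\omega$ or of $\mathcal G$ belongs to $\mathcal G$. We show that $\mathcal G=\Gamma$.

First, $\mathcal G$ is not empty, since a boundary point nearest to a point of $\omega$ sees that point.

Second, $\mathcal G$ is closed. Let $x\in\overline{\mathcal G}$. By Sard's theorem for the map $z\mapsto(z-x)/|z-x|$ on $\Gamma\setminus\{x\}$, almost every inward ray from $x$ first meets $\Gamma$ transversally. So $x$ sees some $z\in\Gamma$. A point of $\mathcal G$ close to $x$ also sees $z$. By symmetry $z\in\mathcal G$, and hence $x\in\mathcal G$.

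Finally, suppose that the compact set $\Gamma\setminus\mathcal G$ is not empty. Since $\Omega$ is connected, some $y\in\Omega$ is equidistant from $\mathcal G$ and $\Gamma\setminus\mathcal G$. The ball $B(y,\dist(y,\Gamma))\subset\Omega$ is tangent to $\Gamma$ at a point of each set. These two points see each other along a chord of the ball, which is a contradiction.

Thus $\Gamma$ is covered by finitely many of the neighborhoods $\mathcal N$ in the definition of $\mathcal G$. By \eqref{rel}, for each $j$ one of them satisfies $\sup_{\mathcal N}|\partial_\nu\varphi_j|\geq c$. Hence $1/\|\varphi_j\|_{L^2(\omega)}$ is tame.
\end{proof}

\section{Stabilization result}\label{stab}

It remains to pass from the eigenfunctions of the Laplacian to the resolvent of $\A$.

\begin{prop}\label{Pres}
Let $\Omega$ satisfy the conclusion of Theorem \ref{T3}, and let $a$ satisfy \eqref{a}. There is $p$ such that
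\[
\|(\A-i\lambda)^{-1}\|_{\mathcal L(\mathcal H)}\leq\Theta^{\circ p}(|\lambda|)\qquad\text{for real }\lambda,\ |\lambda|\gg1 .
\]
\end{prop}

\begin{proof}
Let $\chi\in C_0^\infty(\omega)$ be real and equal to $1$ on a ball. From
\[
\mu_j\int\chi^2\varphi_j^2=\int\nabla\varphi_j\cdot\nabla(\chi^2\varphi_j)
\]
we get $\|\chi\varphi_j\|_{L^2}\leq C\|\nabla\varphi_j\|_{L^2(\omega)}$. So Theorem \ref{T3} provides a tame sequence $G_j\geq1$ such that, for large $j$, \eqref{iso} holds with $G=G_j$ and $\|\nabla\varphi_j\|_{L^2(\omega)}\geq1/G_j$.

Suppose that $(\A-i\lambda)(u,v)=(F_1,F_2)$, with $\|(u,v)\|_{\mathcal H}=1$ and $\delta=\|(F_1,F_2)\|_{\mathcal H}\leq1$. Then $v=F_1+i\lambda u$, and
\[
(\Delta+\lambda^2)u=F_2+i\lambda F_1-\dv(a\nabla v).
\]
By \eqref{diss}, $\int a|\nabla v|^2\leq\delta$. Hence
\begin{equation}\label{two}
\|(\Delta+\lambda^2)u\|_{H^{-1}}\leq C|\lambda|\delta^{1/2},\qquad\|\nabla u\|_{L^2(\omega)}\leq C\delta^{1/2}.
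\end{equation}
Let $\mu_j$ be an eigenvalue nearest to $\lambda^2$. Then $\mu_j\leq2\lambda^2$, $j\leq C|\lambda|^n$, and $j\to\infty$ as $|\lambda|\to\infty$. For $l\neq j$ we have $|\mu_l-\lambda^2|\geq1/(2G_j)$, so that $\mu_l/|\mu_l-\lambda^2|\leq C\lambda^2G_j$.

Write $u=c_j\varphi_j+u^\perp$ with $u^\perp$ orthogonal to $\varphi_j$. The two estimates in \eqref{two} give, in turn,
\[
\|\nabla u^\perp\|_{L^2}\leq C|\lambda|^3G_j\delta^{1/2},\qquad|c_j|\leq C|\lambda|^3G_j^2\delta^{1/2}.
\]
Therefore
\[
1\leq C\big(|\lambda|\,\|\nabla u\|_{L^2}+\delta\big)\leq C|\lambda|^5G_j^2\delta^{1/2}.
\]
Together with Theorem \ref{known1}, this bounds the resolvent by $C|\lambda|^{10}G_j^4$, which is at most $\Theta^{\circ p}(|\lambda|)$ for some $p$.
\end{proof}

For the viscous damping $a\,\partial_tu$, estimate \eqref{two} holds with $\|u\|_{L^2(\omega)}$ in place of $\|\nabla u\|_{L^2(\omega)}$. The rest of the argument, including the two proofs below, is unchanged.

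\begin{proof}[Proof of Theorem \ref{T1}]
Here $\Theta^{\circ p}(R)=R^{(q+1)^p}$. Proposition \ref{Pres} and Theorem \ref{known2} give $\|\e^{t\A}\A^{-1}\|\leq C(1+t)^{-\gamma}$ with $\gamma=(q+1)^{-p}$. We conclude with the inequality
\begin{equation}\label{power}
\|\e^{t\A}\A^{-k}\|\leq\|\e^{t\A/k}\A^{-1}\|^k. \qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $N_1(R)=\min(N(R)/3,\ln R)$. Choose a sequence $1=R_0<R_1<\cdots$ such that
\[
N_1(R_l)\geq(l+5)^l\quad(l\geq1),\qquad R_{l+2}>R_{l+1}^{(l+5)^l}\quad(l\geq0),
\]
and set $s=l+4$ on $[R_l,R_{l+1})$. Then $s\to\infty$, so $\Omega_f$ is of class $C^\infty$. If $R_l\leq R<R_{l+1}$ and $1\leq p\leq l$, the first $p$ iterates of $R$ under $\Theta$ stay below $R_{l+2}$. Hence
\[
\Theta^{\circ p}(R)\leq R^{(l+5)^p}\leq R^{N_1(R)} .
\]
Thus \eqref{slow} holds. By Theorem \ref{T3} and Proposition \ref{Pres}, almost surely and for every $a$, there is $R_*$ such that $M(R)\leq R^{N(R)/3}$ for $R\geq R_*$.

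For large $t$ put $R=t^{1/N(t)}\leq t$. If $R\geq R_*$, then $M(R)\leq R^{N(t)/3}=t^{1/3}$, so $M_{\log}(R)=O(t^{1/3}\ln t)$. Theorem \ref{known2} then gives
\[
\|\e^{t\A}\A^{-1}\|\leq C/R=Ct^{-1/N(t)} .
\]
If $R<R_*$, or if $t$ is bounded, the same estimate holds because the semigroup is bounded. Since $N(t/k)\leq N(t)$ for $t\geq k$, inequality \eqref{power} completes the proof.
\end{proof}

\end{document}
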